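\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gv}{\mathfrak v}
\newcommand{\gs}{\mathfrak s}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
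\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}
\title{Lower bounds for Maass forms on split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an irreducible symmetric space of non-compact type other than the hyperbolic plane. We show that $S$ has a compact congruence quotient carrying Maass forms whose sup norms exceed a fixed power of the eigenvalue. Brumley and Marshall proved this when the isometry group of $S$ is not split, and expected that hypothesis to be necessary. We treat every split group apart from $\SL_2$, with explicit exponents.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y=\Gamma\backslash S$ be a closed locally symmetric manifold of non-compact type. A \emph{Maass form} on $Y$ is a joint eigenfunction $\psi$ of the invariant differential operators on $S$, and we write $\lambda_\psi^2$ for its Laplace eigenvalue. By the local Weyl law, the values of $L^2$-normalized Maass forms at a given point have size one in mean square. The random wave model goes further, and suggests the bound
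\begin{equation}\label{Lindelof}
\|\psi\|_\infty\ll_\epsilon(1+\lambda_\psi)^\epsilon\|\psi\|_2 .
\end{equation}
Iwaniec and Sarnak \cite{IS} conjectured \eqref{Lindelof} for hyperbolic surfaces. Rudnick and Sarnak \cite{RS} found that it fails on certain arithmetic hyperbolic $3$-manifolds. A sequence of Maass forms for which it fails is called \emph{exceptional}.

One would like to know which geometries admit exceptional sequences. The most general answer so far is due to Brumley and Marshall \cite{BM}: if $S=G/K$ with $G$ simple and \emph{not split} over $\R$, then some compact quotient of $S$ has one. This accounts for the contrast between $\SL_2(\C)$ and $\SL_2(\R)$, and they suggest \cite[\S1.2]{BM} that the hypothesis cannot be dropped. We show that it can be dropped for every group except $\SL_2(\R)$.

\subsection{Statement of results}

\begin{theorem}\label{thm1}
Let $S$ be an irreducible Riemannian symmetric space of non-compact type, other than the hyperbolic plane. There are a compact congruence manifold $Y=\Gamma\backslash S$, a number $\delta>0$, and Maass forms $\psi_i$ on $Y$ such that
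\[
\lambda_{\psi_i}\to\infty\qquad\text{and}\qquad\|\psi_i\|_\infty\gg\lambda_{\psi_i}^\delta\|\psi_i\|_2 .
\]
\end{theorem}

The Iwaniec--Sarnak conjecture asserts that the one exception is genuine. The cases not covered by \cite{BM} follow from a more precise statement.

\begin{theorem}\label{thm2}
Let $G$ be a split simple real group of rank at least two, and define $\delta$ as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
G&A_n&B_n&C_n\ (n\geqslant3)&D_n\ (n\geqslant 4)&G_2&F_4&E_6&E_7&E_8\\ \hline
\delta&\frac{n-1}4&\frac{n-1}2&n-2&\frac{n-2}2&1&\frac4{17}&\frac1{42}&\frac1{10}&1
\end{array}
\]
For every real quadratic field $F$ there is a compact congruence manifold $Y=\Gamma\backslash G/K$, arising from a group over $F$, with the following property. For every $\epsilon>0$ and every large $T$, there is a Maass form $\psi$ on $Y$ with $\lambda_\psi\leqslant T$ and $\|\psi\|_\infty\gg_\epsilon T^{\delta-\epsilon}\|\psi\|_2$.
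\end{theorem}

\subsection{Remarks on the main theorem}

After \cite{RS}, exceptional sequences were constructed by Donnelly \cite{Do} on hyperbolic manifolds of higher dimension, by Mili\'cevi\'c \cite{Mi} on a larger class of $3$-manifolds, and, conditionally, by Lapid and Offen \cite{LO} for $\GL_n(\C)$. Brumley and Marshall \cite{BM2} later obtained explicit exponents for $\mathrm O(n,m)$ with $n>m$ and $n+m$ even, and Menes \cite{Me} studied the volume aspect. The groups in \cite{RS,Do,Mi,LO,BM,BM2} are all non-split. Our exponent in type $A$ agrees with the one found by Blomer \cite{Bl} for Epstein zeta functions, which are Eisenstein series on a non-compact quotient.

The forms of \cite{BM} occur in every spectral window. Those of Theorem \ref{thm2} have spectral parameters within a bounded distance of the walls. It remains plausible that \eqref{Lindelof} holds on split groups away from the walls.

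In types $F_4,E_6,E_7,E_8$ the proof gives Hecke eigenfunctions. In these types we do not expect the exponents to be optimal.

\subsection{A concrete example}

The integral isometries of $x_1^2+x_2^2-\sqrt2\,(x_3^2+x_4^2+x_5^2)$ form a cocompact lattice in the split group $\SO(2,3)$. A deep enough congruence subgroup gives a compact quotient of the Siegel upper half-space of genus two. It carries Maass forms with $\|\psi\|_\infty\gg\lambda_\psi^{1/2-\epsilon}\|\psi\|_2$.

\subsection{The method of proof}

As in \cite{RS}, we exhibit a small family of forms that carries a large mean square. On a split group the Hecke returns to a point, used in \cite{Mi,BM}, are too weak to single out such a family.

For the classical groups and $G_2$ we use theta series (Section \ref{sec:theta}). Outside type $A$, this is the argument of \cite{RS} with a totally geodesic cycle in place of a point.

For $F_4$ and $E_6$ we use cycles attached to $\mathrm{Spin}_9$ and $F_4$. A form with a non-zero period has a very singular spectral parameter. We run the comparison of trace formulae from \cite{Mi,BM} on such parameters only.

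For $E_7$ and $E_8$ the families defined by cycles are too large for this. Instead we pass to a quadratic extension $E/F$ that splits the group, and restrict the automorphic minimal representation over $E$ to the anisotropic group over $F$. We prove that the minimal representation has a non-zero period over a subgroup of type $A_7$ or $D_8$, and deduce that its restriction is large at a point (Section \ref{sec:periods}).

In these four types we need a trace formula with amplifiers of nearly the length predicted by the density conjecture of Sarnak and Xue \cite{SX}. This requires bounds for orbital integrals with sharp exponents, in place of the unspecified exponents of \cite{ST} used in \cite{BM}. They are proved in Sections \ref{sec:trace} and \ref{sec:real}.

\section{Notation and two lemmas}

\subsection{Algebraic groups}\label{sec:groups}

Let $v_0,v_1$ be the real places of $F$. Fix $a\in\cO_F$ that is positive at $v_0$ and negative at $v_1$, and put $F'=F(\sqrt a)$. Let $\gk_\Q+\p_\Q$ be the decomposition of a split simple Lie algebra over $\Q$ under its Chevalley involution. Following Borel (see \cite[\S2]{BM}), let $\bG$ be the simply connected $F$-group with Lie algebra $F\gk_\Q+\sqrt aF\p_\Q$. Let $\bK$ be the fixed group of the involution.

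Then $\bG$ splits over $F'$, the group $\bG(F_{v_1})$ is compact, and $G=\bG(F_{v_0})$ is split with maximal compact subgroup $K=\bK(F_{v_0})$. Write $\g=\gk+\p$ for the Lie algebra of $G$, and $\ell$ for its rank. Let $\ga\subset\p$ be maximal abelian, and identify $\ga$ with its dual. We use $\Phi$, $W$, $\rho$ and $\theta$ for the roots, the Weyl group, the half-sum of positive roots, and the highest root. The simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in Bourbaki. Long roots have squared length $2$.

Fix a compact open subgroup $K_f=\prod K_v$ of $\bG(\A_f)$. Let $\Sigma$ be a large finite set of places, outside which $K_v$ is hyperspecial and all fixed data have good reduction. We take one $K_v$ so small that the eigenvalues of any of its elements in a faithful representation generate a torsion-free group. Put $\Gamma=\bG(F)\cap K_f$ and $Y=\Gamma\backslash G/K$.

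\subsection{Maass forms}

Sums over $\psi$ run over an orthonormal basis of Maass forms. In Sections \ref{sec:compare}--\ref{sec:trace} these are also Hecke eigenfunctions away from $\Sigma$. We write $\widehat f(\psi)$ for the eigenvalue of a convolution operator $f$.

Since $G$ is split, the spectral parameter $\nu_\psi\in\ga_\C/W$ may be identified with the infinitesimal character. It satisfies $-\overline\nu\in W\nu$, $|\Re\nu|\leqslant|\rho|$ and $\lambda^2=|\rho|^2-\langle\nu,\nu\rangle$. Throughout, $T$ is large. The small constant $\epsilon$ and the large constant $A$ may change from line to line.

\subsection{Two lemmas}

Let $k_T$ be the convolution square of a non-negative radial bump function on $G/K$, of mass one and radius $1/T$. Then $0\leqslant\widehat k_T(\psi)\ll_A(1+\lambda_\psi/T)^{-A}$. The first lemma is a weak form of the Kuznecov formula \cite{Ze}.

\begin{lemma}\label{Kuz}
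Let $\cP$ be a non-empty finite sum of volume measures of closed, immersed, totally geodesic submanifolds of codimension $c$. Then $\sum_\psi\widehat k_T(\psi)|\cP\psi|^2\asymp T^c$.
\end{lemma}

\begin{proof}
The sum is the integral of the kernel of $k_T$ against $\cP\otimes\cP$. This kernel is non-negative and $O(T^{\dim Y})$. It is supported within $O(1/T)$ of the diagonal, and is $\gg T^{\dim Y}$ within a smaller multiple of $1/T$.
\end{proof}

The second is a version of the thickening argument of Margulis and Eskin--McMullen \cite{EM}. Let $\Lambda$ be a lattice in a connected semisimple Lie group $\mathcal G$ with finite centre. Let $X_0\in\mathrm{Lie}\,\mathcal G$ be non-zero with $\mathrm{ad}X_0$ diagonalizable over $\R$, and let $\mathfrak q$ be the sum of its eigenspaces with eigenvalue $\leqslant0$. Let $\mathcal H$ be a closed subgroup with $\mathrm{Lie}\,\mathcal H+\mathfrak q=\mathrm{Lie}\,\mathcal G$, and let $\xi\in C_c(\mathcal H)$.

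\begin{lemma}\label{wave}
For $\phi\in C^\infty(\Lambda\backslash\mathcal G)$, $p\in\{1,2\}$ and $s\geqslant0$, we have
\[
\int_{\mathcal H}|\xi(h)|\,|\phi(he^{-sX_0})|^p\,dh\ll\sum_X\|X\phi\|_p^p,
\]
where $X$ runs over the monomials of degree at most $\dim\mathcal G$ in a basis of the Lie algebra. Suppose that $\Lambda$ is irreducible, that $\mathcal G$ has no compact factor, and that the right side is finite for $p=1$. Then $\int\xi(h)\phi(he^{-sX_0})\,dh$ tends to $\int\xi$ times the mean of $\phi$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Choose a complement $\mathfrak c\subset\mathfrak q$ to $\mathrm{Lie}\,\mathcal H$. The map $\Ad(e^{sX_0})$ is bounded on the subalgebra $\mathfrak q$. So near $0\in\mathfrak c$, the derivatives of $x\mapsto\phi(he^xe^{-sX_0})$ are bounded by those of $\phi$. Sobolev's inequality in $x$, integrated over $h$, gives the first claim. For $\phi\in C_c^\infty$ the second follows by averaging over small $x$ and using the Howe--Moore theorem. The first claim extends it to general $\phi$ by density.
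\end{proof}

\section{A comparison of spectral sums}\label{sec:compare}

Until Section \ref{sec:theta}, $\bG$ has type $F_4$, $E_6$, $E_7$ or $E_8$. Here we state an upper bound and a lower bound, and deduce the theorems from them.

\subsection{Degenerate forms}

Let $L$ be a Levi subgroup of the type shown below. Let $\gv\subset\ga$ be the Lie algebra of its centre, and put $r=\dim\gv$ and $u=|\Phi^+|-|\Phi_L^+|$.
\[
\begin{array}{c|cccc}
\bG&F_4&E_6&E_7&E_8\\ \hline
L&B_3&D_4&D_6&E_7\\
(r,u)&(1,15)&(2,24)&(1,33)&(1,57)
\end{array}
\]
Call $\psi$ \emph{degenerate} if $\nu_\psi\in W(\rho_L+\gv_\C)$. Let $\cD(T)$ be the set of degenerate basis elements with $\lambda_\psi\leqslant T$.

In type $F_4$ put $P=T^{16/17}$, and in type $E_6$ put $P=T^{23/21}$. In these types we use the self-adjoint amplifier
\[
\cA=\sum_v\tau(v,\theta^\vee),\qquad\tau(v,\kappa)=q_v^{-\langle\rho,\kappa\rangle}\mathbf 1_{K_v\kappa(\varpi_v)K_v}.
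\]
The sum is over the $\asymp P/\log P$ places $v\notin\Sigma$ that split in $F'$ and satisfy $P\leqslant q_v\leqslant2P$.

\subsection{The two bounds}

\begin{theorem}\label{upper}
In types $F_4$ and $E_6$ we have $\sum_{\psi\in\cD(T)}|\widehat\cA(\psi)|^2\ll PT^{u+r+\epsilon}$. In type $E_7$ we have $\#\cD(T)\ll T^{79/5+\epsilon}$, and in type $E_8$ we have $\#\cD(T)\ll T^{26}$.
\end{theorem}

\begin{prop}\label{lower}
In types $F_4$ and $E_6$ we have
\[
\sum_{\psi\in\cD(T)}|\widehat\cA(\psi)|^2\|\psi\|_\infty^2\gg T^{8-\epsilon}P^{10},\quad\text{respectively}\quad T^{14-\epsilon}P^{12}.
\]
In types $E_7$ and $E_8$, if $K_f$ is small enough, we have $\sum_{\psi\in\cD(T)}|\psi(1)|^2\gg T^{d-\epsilon}$, with $d=16$ and $d=28$ respectively.
\end{prop}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Divide the lower bound by the upper bound. In the four types, some $\psi\in\cD(T)$ has $T^\epsilon\|\psi\|_\infty^2$ at least a constant times
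\[
T^{-8}P^9=T^{8/17},\qquad T^{-12}P^{11}=T^{1/21},\qquad T^{1/5},\qquad T^2 .
\]
Together with Section \ref{sec:theta}, this proves Theorem \ref{thm2}.

Theorem \ref{thm1} follows when $G$ is split, since Maass forms of bounded eigenvalue have bounded sup norm. When $G$ is not split it is \cite[Theorem 1.2 and Proposition 1.3]{BM}. \qed

\section{Bounds for average periods}\label{sec:periods}

This section proves Proposition \ref{lower}.

\subsection{Types $F_4$ and $E_6$}

Consider conjugation by $\omega_4^\vee(-1)$ in type $F_4$, and the pinned diagram automorphism in type $E_6$. These involutions commute with the Chevalley involution, so they act on $\bG$. The fixed group $\bH$ has type $B_4$ or $F_4$, and it splits over $F'$. Let $\cP$ be the period over $\bH(F)\backslash\bH(\A)$. It is supported on a cycle of codimension $c=28-20=8$ or $c=42-28=14$.

Suppose $\cP\psi\neq0$. Then $\nu_\psi$ is the infinitesimal character of a non-zero function on $\bH(F_{v_0})\backslash G$. The centralizer of a Cartan subspace of this symmetric space is conjugate to $L$. Hence an element of the centre of the enveloping algebra acts as zero on such functions if it vanishes on $\rho_L+\gv_\C$ \cite{He}. So $\psi$ is degenerate.

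The highest coroot $\theta^\vee$ of $\bG$ is also that of $\bH$. Therefore
\[
\int_{\bH(F_v)}\tau(v,\theta^\vee)\geqslant q_v^{\langle2\rho_H-\rho,\theta^\vee\rangle}=q_v^m,
\]
where $m=12-8=4$ or $m=16-11=5$. Put $T'=T^{1-\epsilon}$, and integrate the automorphic kernel of $k_{T'}\otimes\cA$ against $\cP\otimes\cP$. All terms of the kernel are non-negative. Keeping those from $\bH(F)$ gives
\[
\sum_\psi\widehat k_{T'}(\psi)\widehat\cA(\psi)|\cP\psi|^2\gg T'^cP^{m+1}/\log P.
\]
By Cauchy--Schwarz and Lemma \ref{Kuz}, $\sum\widehat k_{T'}(\psi)|\widehat\cA(\psi)|^2|\cP\psi|^2\gg T^{c-\epsilon}P^{2m+2}$. The terms with $\lambda_\psi>T$ are negligible, and the claim follows.

\subsection{The minimal representation}

Now let $\bG$ have type $E_7$ or $E_8$. Put $E=F(\sqrt{-1})$, with complex places $w_0,w_1$ above $v_0,v_1$. A set of $\ell$ orthogonal roots gives a maximal torus $\bT\subset\bK$ of $\bG$, generated by copies of $\SO_2$. It splits over $E$, and conjugation acts on its characters by $-1$. In the rest of this section, roots refer to $\bT$.

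The group $\bK$ has type $A_7$ or $D_8$. It acts on $\p_\C$ by $\Lambda^4\C^8$ or a half-spin representation. Choose a maximal unipotent subgroup $N_K$ of $\bK_E$ normalized by $\bT$. Let $\beta$ be the highest weight of $\p_\C$. It is a root of $\bG$ and a fundamental weight of $\bK$. Let $\sigma$ be the simple root of $\bK$ with $\langle\beta,\sigma\rangle=1$.

The coroot $\beta^\vee$ gives a grading $\g_{-2}+\dots+\g_2$ over $E$. Let $U=\exp(\g_1+\g_2)$. This is a Heisenberg group of dimension $2d+1$, with centre $Z=\exp\g_2$. The group $N=U\cap\bK$ is the abelian unipotent radical of a maximal parabolic subgroup of $\bK_E$, and it has dimension $d$. So $NZ$ is maximal abelian in $U$. Let $M$ be the derived group of the Levi factor of this parabolic.

Fix a non-trivial character $\mathbf e$ of $Z(E)\backslash Z(\A_E)$, and extend it trivially to $N$. Let $\cU$ be the enveloping algebra of $\g_\C$ and $\cZ$ its centre. We use the following known facts.
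\begin{enumerate}
\item[(M1)] A residue of the spherical Borel Eisenstein series generates an irreducible representation $\Pi=\otimes\Pi_w$ in $L^2(\bG(E)\backslash\bG(\A_E))$. Each $\Pi_w$ is spherical with parameter $\rho-\omega_4$ \cite{GRS}.
\item[(M2)] For almost all $w$, the $(Z,\mathbf e)$-coinvariants of $\Pi_w$ form an irreducible representation of $U(E_w)$ \cite{GRS,GS}. So the $(NZ,\mathbf e)$-equivariant functionals on $\Pi_w$ form a line.
\item[(M3)] At a complex place, both copies of $\cU$ act through $\cU/\cJ$. Here $\cJ$ is the Joseph ideal, the maximal ideal with infinitesimal character $\rho-\omega_4$. We have $\mathrm{gr}(\cU/\cJ)=\bigoplus_{j\geqslant0}V_{j\theta}$, the coordinate ring of the closure of the minimal orbit. The simple module of highest weight $-\chi$ is killed by $\cJ$ exactly when
\[
\chi=\omega_4+\alpha_{i_1}+2\alpha_{i_2}+\dots+j\alpha_{i_j},
\]
where $j\geqslant0$ and $4,i_1,\dots,i_j$ is a path without repetition in the Dynkin diagram (\cite{Jo}; see \cite[Table 1]{AM}).
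\end{enumerate}
Elements of $\Pi$ are always taken to be smooth vectors. If $\phi\in\Pi$ is fixed by $K_f$ and by $\bG(F_{v_1})$, then its restriction to $G\subset\bG(E_{w_0})$ is a function on $\Gamma\backslash G$.

\begin{lemma}\label{degenerate}
A Maass form that is not orthogonal to such a restriction is degenerate.
\end{lemma}

\begin{proof}
The algebra $\cZ$ acts on the restriction through its diagonal map to $(\cU/\cJ\otimes\cU/\cJ)^{\g}$. By (M3), the associated graded of this algebra has as a basis the powers of the invariant pairing. So the algebra is a polynomial ring in the Casimir element. The characters of $\cZ$ that factor through it form an irreducible curve, which we now identify.

The longest path in (M3) gives $\chi=4\omega_7$ or $\chi=5\omega_8$. The highest weight vector generates a Verma module for the $\mathfrak{sl}_2$ of $\alpha_\ell$. The tensor square of this Verma module has a singular vector of each weight $-2\chi-j\alpha_\ell$, $j\geqslant0$. For weight reasons these vectors are singular for $\g_\C$. So the curve is $W(\rho-2\chi+\C\alpha_\ell)$.

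The roots orthogonal to $\alpha_\ell$ form a system of the type of $L$. Its simple roots are $\alpha_1,\dots,\alpha_{\ell-2}$ and $\alpha_2+\alpha_3+2(\alpha_4+\dots+\alpha_{\ell-1})+\alpha_\ell$. Each has inner product $1$ with $\rho-2\chi$. Hence the curve is $W(\rho_L+\gv_\C)$.
\end{proof}

Let $\widetilde\bK$ be the simply connected cover of $\bK$.

\begin{lemma}\label{integrable}
Every $\phi\in\Pi$ is integrable on $\widetilde\bK(E)\backslash\widetilde\bK(\A_E)$. Its mean $\cM(\phi)$ depends continuously on $\phi$.
\end{lemma}

\begin{proof}
Let $|\cdot|^\chi$ be an unnormalized exponent of $\Pi$ along a Borel subgroup. Its leading coefficient is a highest weight vector of weight $-\chi$ in the dual of $\Pi_{w_0}$. So $\chi$ is as in (M3), and $|\chi|^2=|\omega_4|^2+j(j+1)$. This is at most $c_0^2$, where $c_0^2=24$ for $E_7$ and $c_0^2=50$ for $E_8$.

A Siegel set of $\widetilde\bK$ consists of elements $t_xg$. Here $g$ is bounded, and $t_x\in\bT(\A_E)$ has logarithm $x$, which is dominant for $\bK$. The Haar measure is $O(e^{-2\rho_K(x)}dx)$. After conjugating by a rational Weyl element, \cite[Lemma I.4.1]{MW} gives $\phi(t_xg)\ll e^{(c_0+\epsilon)|x|}$. By the Casselman--Wallach theorem, the bound extends continuously to smooth vectors.

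On the other hand, if $h_K$ is the Coxeter number of $\bK$, then
\[
2\rho_K(x)\geqslant\frac1{\sqrt2|x|}\sum_{\alpha\in\Phi_K^+}\alpha(x)^2=\frac{h_K}{\sqrt2}|x|.
\]
Since $h_K^2/2$ is $32$ or $98$, the integral converges.
\end{proof}

\subsection{Non-vanishing of the period}

We first bound a local coefficient from below.

\begin{lemma}\label{localW}
For almost all $w$, let $l$ be the functional in (M2), and let $\phi_w$ be the spherical vector. Then $l(\phi_w)\neq0$. With $q=q_w$, we have
\[
l(\sigma^\vee(\varpi^j)\phi_w)/l(\phi_w)\geqslant(1-q^{-1})q^{-j}\qquad(j\geqslant1),
\]
and the left side vanishes for $j<0$.
\end{lemma}

\begin{proof}
Choose a positive system $\Phi'$ for $\bG$ in which $\beta$ is the simple root $\alpha_4$. It contains exactly one root from each pair $\{\alpha,\beta-\alpha\}$ in $\g_1$. The element $-s_\beta\in W$ swaps each pair, so we may assume that $\Phi'$ omits some root of $N$. After applying an element of $W_M$, it also contains the positive roots of $M$. It then omits the lowest root $\sigma$ of $N$. Let $N'$ be the unipotent group of $\Phi'$.

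As $\omega_4-\rho$ is antidominant, $\Pi_w$ embeds in the unnormalized induction of $|\omega_4|$. The Jacquet integral for the $\SL_2$ of $\beta$ gives a functional $l'$. It transforms under $N'$ by the character that is $\mathbf e$ on $Z$ and trivial on the other root groups. For $t\in\bT(E_w)$, the value $l'(t\phi_w)$ is a positive multiple of $\max(0,1+\mathrm{ord}\,\beta(t))$. Since $\beta$ is not a root of $\bK$, the Iwasawa decomposition of $\bK$ shows that $l'(g\phi_w)\geqslant0$ for all $g\in\bK(E_w)$.

We may take $l(\phi)=\int_{(N\cap N')\backslash N}l'(n\phi)\,dn$. This is a change of polarization in $U$, so the integrand has compact support. Put $N_\sigma=s_\sigma N_Ks_\sigma^{-1}$, and for $g\in\bK(E_w)$ put
\[
f(g)=\int_{(N_\sigma\cap N')\backslash N_\sigma}l'(ng\phi_w)\,dn .
\]
Then $f\geqslant0$, $f(1)>0$, and $f$ is left invariant under the root group of $-\sigma$. Comparing roots gives $l(g\phi_w)=\int f(x_\sigma(z)g)\,dz$. Also $f(\sigma^\vee(y))=0$ for $|y|>1$, by equivariance under $Z$. The Iwasawa decomposition of $\SL_2$ now gives
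\[
l(\sigma^\vee(y)\phi_w)=|y|^2\Big(f(\sigma^\vee(y))+\int_{|z|>1}f(\sigma^\vee(yz))\,dz\Big).
\]
This is $0$ for $|y|>1$, and $f(1)$ for $|y|=1$. For $|y|=q^{-j}$, the shell $|z|=q^j$ alone contributes $(1-q^{-1})q^{-j}f(1)$.
\end{proof}

Let $\square$ be the Euclidean Laplacian of $Z(E_{w_0})\simeq\C$, acting on $\Pi$.

\begin{prop}\label{nonzero}
If $K_f$ is small enough, then for every $n\geqslant0$ there is $\phi\in\Pi$, fixed by $K_f$ and $\bG(F_{v_1})$, with $\cM(\square^n\phi)\neq0$.
\end{prop}

\begin{proof}
Let $\cW_\phi$ be the Fourier coefficient of $\phi$ along $(NZ,\mathbf e)$. It is not identically zero on $\Pi$, because $Z$ acts non-trivially and $NZ$ is maximal abelian in $U$. By (M2) and strong approximation, $\cW_\phi$ is left invariant under the adelic points of the simply connected cover of $M$.

Choose $\phi$ with $\cW_\phi(1)\neq0$. Choose a finite set $\Sigma'\ni w_0,w_1$ outside which $\phi$ is spherical and Lemma \ref{localW} holds. Convolving $\phi$ with a Schwartz function on $Z(E_{\Sigma'})$ multiplies $\cW_\phi(\sigma^\vee(y))$ by its Fourier transform. We choose this transform in $C_c^\infty(E_{\Sigma'}^\times)$, so that the new function $\cW_\phi(\sigma^\vee(y))$ on $E_{\Sigma'}^\times$ is non-negative, and positive at $1$. The constant term of the new $\phi$ along $Z$ vanishes on $\bT(\A_E)$. The vector $\phi'=(-\square)^n\phi$ has the same properties and the same level.

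Embed $t>0$ at both complex places. Since $\beta^\vee(t)\sigma^\vee(t^{-2})$ lies in $M$, Fourier expansion along $Z$ gives
\[
\int_{N(E)\backslash N(\A_E)}\phi'(x\beta^\vee(t))\,dx=\sum_{y\in E^\times}\cW_{\phi'}(\sigma^\vee(yt^2)).
\]
As $t\to0$ the left side tends to $\cM(\phi')$, by Lemmas \ref{wave} and \ref{integrable} and strong approximation.

By (M2) and Lemma \ref{localW}, the terms on the right are non-negative. Consider the $y$ that are integral outside $\Sigma'$ and have $yt^2$ close to $1$ in $E_{\Sigma'}$. There are $\asymp t^{-8}$ of them, and each contributes $\gg t^{-8}\prod_{w\mid y}(1-q_w^{-1})$. The average of $\sum_{w\mid y}q_w^{-1}$ over these $y$ is bounded. So the right side is $\gg1$, and $\cM(\phi')>0$.

It remains to obtain invariance at $w_1$. By continuity, $\cM\circ\square^n$ is non-zero on some pure tensor of the same level. Varying its component at $w_1$ gives a non-zero functional $l$ on $\Pi_{w_1}$, invariant under $\gk_\C\oplus\gk_\C$. Let $\phi_1$ be the vector fixed by the maximal compact subgroup $\bG(F_{v_1})$. It is killed by the diagonal copy of $\g_\C$, so $(\cU\otimes1)\phi_1$ is dense. The non-zero functional $X\mapsto l((X\otimes1)\phi_1)$ kills $\gk\cU+\cU\gk$. Since $G$ is split, $\cU=\gk\cU+\cU\gk+\cZ$. Hence $l(\phi_1)\neq0$.
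\end{proof}

\subsection{Proof of Proposition \ref{lower} in types $E_7$ and $E_8$}

We test against a localized vector, in the spirit of \cite{BR,NV}. Fix $\epsilon$, take $n$ large in terms of $\epsilon$, and let $\phi$ be as in Proposition \ref{nonzero}. Put $t_T=\beta^\vee(T^{-1/2})\in\bK(E_{w_0})$. Define $\varphi(g)=\phi(gt_T)$ on $\Gamma\backslash G$.

The map $\Ad(t_T^{-1})$ multiplies $\g_j$ by $T^{j/2}$. Complex conjugation swaps $\g_j$ and $\g_{-j}$. So Lemma \ref{wave} applies to $G$ inside $\bG(E\otimes\R)$, and to the preimage of $K$ inside $\widetilde\bK(E\otimes\R)$. Let $\gs=\g\cap(\g_2+\g_{-2})$, a real plane in $\p$. By (M1) and Lemma \ref{wave}, for bounded $X_i$ we have
\begin{equation}\label{localized}
\|X_1\cdots X_j\varphi\|_2\ll\begin{cases}T^j&\text{if all }X_i\in\g,\\T^{j/2}&\text{if all }X_i\in\gs^\perp.\end{cases}
\end{equation}

Let $\Omega$ be the Casimir element of $G$. Then $T^{-2}\Ad(t_T^{-1})\Omega$ tends to a positive multiple of $\square$. By Lemmas \ref{wave} and \ref{integrable}, the mean of $T^{-2n}\Omega^n\varphi$ over $K$ tends to a positive multiple of $\cM(\square^n\phi)$. Expanding it spectrally, we get
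\[
\sum_\psi(\lambda_\psi/T)^{2n}|\langle\varphi,\psi\rangle|\,|\psi(1)|\gg1 .
\]
Only degenerate forms occur, by Lemma \ref{degenerate}. Those with $\lambda_\psi>T^{1+\epsilon}$ contribute $o(1)$ by \eqref{localized}. Those with $\lambda_\psi<T^{1-\epsilon}$ contribute $o(1)$ because $n$ is large.

Let $\mathsf E$ be the spectral projector of $-\Omega$ on $L^2(\Gamma\backslash G)$ for the interval $[T^{2-2\epsilon},T^{2+2\epsilon}]$. The sum of $|\langle\varphi,\psi\rangle|^2$ over the remaining $\psi$ is $\int_K\langle\mathsf E\varphi,k\varphi\rangle\,dk$. By Cauchy--Schwarz it suffices to prove
\begin{equation}\label{Kproj}
\int_K\langle\mathsf E\varphi,k\varphi\rangle\,dk\ll\vartheta^{2d},\qquad\vartheta=T^{2\epsilon-1/2}.
\end{equation}

First suppose that some unit vectors of $\gs$ and $k\gs$ are within $\vartheta$ of each other. The group $\bT(F_{v_0})$ is transitive on the unit circle of $\gs$. The grading shows that the stabilizer in $K$ of a point of this circle has the same complexified Lie algebra as $M$. The fixed space of this algebra in $\p$ is $\gs$, so the stabilizer preserves $\gs$. Thus $k$ lies within $O(\vartheta)$ of the stabilizer of $\gs$, which has codimension $2d$. Such $k$ contribute $O(\vartheta^{2d})$.

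For all other $k$, each unit vector of $\g$ is a sum of vectors of length $O(1/\vartheta)$ from $k\gs^\perp$ and $\gs^\perp$. Expand $\Omega^m$ in this way, and move the factors from $k\gs^\perp$ to the left. Each commutator lowers the degree by one and costs a further factor $1/\vartheta$. Now apply \eqref{localized} to both sides of the inner product:
\[
\langle\mathsf E\varphi,k\varphi\rangle=\langle\Omega^m(\Omega^{-m}\mathsf E\varphi),k\varphi\rangle\ll T^{-2m(1-\epsilon)}\sum_{j\leqslant 2m}\vartheta^{-2m-j}T^{m-j/2}\ll T^{-2m\epsilon}.
\]
Taking $m$ large gives \eqref{Kproj}. \qed

\section{The amplified trace formula}\label{sec:trace}

This section proves Theorem \ref{upper}. Put $\mu=\omega_7^\vee$ in type $E_7$, and $\mu=\theta^\vee$ in the other types. The length of the amplifier is measured by $R$. We take $R=P^2$ in types $F_4$ and $E_6$, $R=T^{13/5}$ in type $E_7$, and $R=T^{15/7}$ in type $E_8$.

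\subsection{The test functions}\label{sec:test}

Take radial, non-negative, positive definite bump functions on $\gv$ and $\gv^\perp$, of mass one and small support. Let $g_1,g_2$ be their Laplace transforms, and put $h_0(\nu)=g_1(\nu_\gv/T)g_2(\nu_{\gv^\perp})$.

In types $F_4$ and $E_6$ let $\mu'=0$. In types $E_7$ and $E_8$ we amplify at $v_0$, and let $\mu'\in W\mu$ be an $L$-dominant element orthogonal to $\gv$. It is a half-spin weight of $D_6$ or the highest root of $E_7$, so $\langle\rho_L,\mu'\rangle$ is $15/2$ or $17$. Put
\[
h_1(\nu)=\sum_{w\in W}h_0(w\nu)R^{\langle w\nu,\mu'\rangle/2},\qquad h(\nu)=h_1(\nu)h_1(-\nu).
\]
Then $h(\nu_\psi)=|h_1(\nu_\psi)|^2$ for every $\psi$.

In types $F_4$ and $E_6$ we have $h(\nu_\psi)\gg1$ on $\cD(T)$. Indeed, if the supports are small enough, one term of $h_1$ has real part at least $1/2$, and all terms have real part at least $-1/(4|W|)$.

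In types $E_7$ and $E_8$ we have
\begin{equation}\label{gain}
h(\nu_\psi)\gg R^{\langle\rho_L,\mu'\rangle}\qquad(\psi\in\cD(T)\smallsetminus\cD(T/2)).
\end{equation}
Indeed, $\lambda_\psi^2$ is real and large, so we may take $\nu_\psi=\rho_L+ix$ with $x\in\gv$ and $|x|\asymp T$. The terms of $h_1$ with $w\gv=\gv$ are positive. The others are negligible, by the decay of $g_2$.

Let $k$ be the bi-$K$-invariant function with spherical transform $h$. Write $h(\nu)=\int_\ga b(x)e^{\langle\nu,x\rangle}dx$, so that $b$ is the Abel transform of $k$. Then $b$ is supported within $O(1)$ of the convex hull of $(\log R)W\mu'$, and $k$ is supported within $O(\log T)$ of $K$. For a derivative $\partial$ of order $n$,
\begin{equation}\label{bbounds}
\|\partial b\|_1\ll T^n,\qquad\|\partial b\|_\infty\ll T^{r+n}.
\end{equation}
The Plancherel density is $O(\prod_{\alpha>0}(1+|\langle\alpha,\nu\rangle|))$, so $k(1)\ll T^{u+r}$.

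At $v_1$ we use the constant function. At the finite places we use $f=\mathbf 1_{K_f}$ in types $E_7$ and $E_8$. In types $F_4$ and $E_6$, the function $f$ is either $\tau(v,\theta^\vee)\tau(v',\theta^\vee)$ with $v\neq v'$, or $\tau(v,\kappa)$ with $\kappa\leqslant2\theta^\vee$. By the Satake isomorphism, $\cA*\cA$ is a combination of $O(P^2)$ such $f$ with bounded coefficients. Only $O(P)$ of them have $f(1)\neq0$.

\subsection{Orbital integrals at finite places}

By the choice of $K_f$, a rational element $\gamma$ that contributes to the trace formula generates a Zariski dense subgroup of a torus. So its centralizer $I$ is a Levi subgroup over $\overline F$, and $\gamma$ lies in the connected centre $Z_I$. We consider only such elements.

Let $C\simeq\bG/I$ be the geometric conjugacy class of $\gamma$, and put $D(\gamma)=\prod_{\alpha\notin\Phi_I}(1-\alpha(\gamma))$. The Killing form defines the square of an invariant top degree form on $C$. Let $\eta_C^2$ be its product with $D(\gamma)$. Over a local field this gives a measure $m_C=|\eta_C|$. We write $O_\gamma$ for the integral against $m_C$ over the conjugacy class of $\gamma$ in the group of points.

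The next proof uses the principle that mild singularities force uniform bounds on $p$-adic volumes; compare \cite{AA}.

\begin{lemma}\label{padic}
Fix a dominant cocharacter $\kappa$. Let $v$ be a finite place. If $\kappa\neq0$, assume that $v\notin\Sigma$ and that $v$ splits in $F'$. Put $\Delta_v=q_v\max(1,|D(\gamma)|_v^{-1})$. Then, uniformly in $v$ and $\gamma$,
\[
m_C(K_v\kappa(\varpi_v)K_v)\ll_\epsilon q_v^{\langle\rho,\kappa\rangle}\Delta_v^\epsilon .
\]
\end{lemma}

\begin{proof}
Fix the Levi subgroup $I$ over $\overline F$, and an integer $n\geqslant1$. Let $Z_I'\subset Z_I$ be the open set of elements with centralizer $I$. Let $\pi_i$ be the fundamental representations, and put $e_i=\langle\omega_i,-w_\circ\kappa\rangle$, where $w_\circ$ is the longest Weyl element. Thus $e=\sum e_i=\langle\rho,\kappa\rangle$. Let $\cX$ be the closure in affine space of the image of
\[
\mathbb G_m\times Z_I'\times(\bG/I)^n\ni(t,z,x_1,\dots,x_n)\longmapsto\big(t,\ (t^{e_i}\pi_i(x_jzx_j^{-1}))_{i,j}\big).
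\]
The fibres are the orbits of the finite group $N_{\bG}(I)/I$. The square of
\[
\eta=dt\wedge dz\wedge t^e\eta_C\wedge\dots\wedge t^e\eta_C
\]
descends to a rational pluricanonical form on $\cX$. Here $dz$ is the invariant form given by a basis of characters. The pair $(\cX,\eta^2)$ is defined over $F'$. If $\kappa=0$, we replace the $\pi_i$ by one faithful $F$-representation. The pair is then defined over $F$, because diagram automorphisms of $\bG$ preserve each class of Levi subgroups.

We first bound the total volume. Over $\C$, consider the set of $g$ for which all $t^{e_i}\pi_i(g)$ are bounded. On it, Harish-Chandra's function satisfies $\Xi(g)\gg|t|_\C^e$. By \eqref{HCbound} below, the $m_C$-measure of this set is $O(|t|_\C^{-e}\log^A(2+1/|t|))$. The relevant $z$ have measure $O(\log^A(2+1/|t|))$. So bounded subsets of $\cX(\C)$ have finite $|\eta|$-measure.

It follows that on a log resolution of $\cX$, the form $\eta^2$ has at most simple poles. Hence $\cX(\cO_v)$ has finite $|\eta|$-measure for every $v$ under consideration. Suppose that the resolution has good reduction at $v$. There are $O(q_v^{\dim\cX-j})$ residue discs meeting $j$ components of the divisor, and each has measure $O(q_v^{j/2-\dim\cX})$. So, uniformly in $v$,
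\begin{equation}\label{Xvol}
\int_{\cX(\cO_v)}|\eta|\ll_n1 .
\end{equation}

We now isolate one class. Let $\mathcal C=C(F_v)\cap K_v\kappa(\varpi_v)K_v$, and assume that $\gamma\in\mathcal C$. The connected centre $Z_\gamma$ of the centralizer of $\gamma$ is canonically isomorphic over $F_v$ to that of any $g\in\mathcal C$. Write $z\mapsto z_g$ for this isomorphism.

The map $Z_I'\times\bG/I\to Z_I'\times\bG$ given by $(z,x)\mapsto(z,xzx^{-1})$ is finite. Indeed it is affine, and it is proper because its source is $\bG\times^{IV}Z_I'V$ for a parabolic $IV$. So the matrix entries of $\Ad(x)$ on $\mathrm{Lie}\,Z_I$ are integral over the polynomials in $xzx^{-1}$, $z$ and $D(z)^{-1}$. They are therefore at most $\Delta_v^A$ when $xzx^{-1}\in\mathcal C$.

Now let $z\in Z_\gamma(F_v)$ have all its characters within $\Delta_v^{-A'}$ of $1$, with $A'$ large. Then $z_g\in K_v$ for all $g\in\mathcal C$. Also $g\mapsto gz_g$ is a measure preserving map to the class of $\gamma z$. The torus $Z_\gamma$ splits over an extension of bounded degree, so these $z$ have measure at least $\Delta_v^{-A''}$. The constants $A'$ and $A''$ depend on neither $v$ nor $n$.

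The tuples $(t,g_1z_{g_1},\dots,g_nz_{g_n})$ with $|t|=q_v^{-1}$ and $g_j\in\mathcal C$ give points of $\cX(\cO_v)$. Each point arises at most $|W|$ times. So \eqref{Xvol} gives $\Delta_v^{-A''-1}(q_v^{-e}m_C(\mathcal C))^n\ll_n1$. Take $n$ large.
\end{proof}

\subsection{The contribution of one class}

Let $J_C$ be the part of the geometric side of the trace formula that comes from $C(F)$.

\begin{lemma}\label{oneclass}
If $C\neq\{1\}$, then $J_C\ll T^\epsilon\sum_\gamma|O_\gamma(k)|$, where $\gamma$ runs over the $G$-conjugacy classes in $C(F_{v_0})$.
\end{lemma}

\begin{proof}
Use Tamagawa measures. Each adelic conjugacy class contains at most $|\ker^1(F,I)|$ rational classes, and $\tau(I)|\ker^1(F,I)|\ll1$ \cite{Ko2}. Let $\varrho$ be the Galois representation on the characters of $I$. It has no invariants, since $\bG$ is anisotropic. By the product formula, the quotient measure on $I(\A)\backslash\bG(\A)$ is, up to bounded factors,
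\[
L(1,\varrho)\prod_{v\nmid\infty}L_v(1,\varrho)^{-1}m_{C,v}\prod_{v\mid\infty}m_{C,v}.
\]

Call a finite place bad if it lies in $\Sigma$, occurs in $f$, or has $|D(\gamma)|_v\neq1$. If $J_C\neq0$, then $D(\gamma)$ has height $T^{O(1)}$. So the product of $\Delta_v$ over the bad places is $T^{O(1)}$, and there are $o(\log T)$ of them. By Lemma \ref{padic} they contribute $O(T^\epsilon)$.

At the other finite places, $I$ has good reduction and $C(F_v)\cap K_v$ is a single $K_v$-orbit \cite[Proposition 7.1]{Ko1}. Counting points gives its measure as $L_v(1,\varrho)(1+O(q_v^{-2}))$. The place $v_1$ contributes $O(1)$.

Finally, $\varrho$ splits over a field of bounded degree and discriminant $T^{O(1)}$. Artin induction and the Brauer--Siegel theorem give $L(1,\varrho)\ll T^\epsilon$.
\end{proof}

\subsection{Counting classes}

As in \cite{FLN}, we parametrize geometric classes by the characters $\chi_i=\mathrm{tr}\,\pi_i$. In type $E_6$, we replace each Galois conjugate pair $\chi_i,\chi_j$ by $\chi_i+\chi_j$ and $\sqrt a(\chi_i-\chi_j)$. All coordinates then lie in $F$. Put $b_i=\langle\omega_i,\mu\rangle$. In increasing order, these numbers are
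\[
F_4:\ 1,2,2,3;\qquad E_6:\ 1,1,2,2,2,3;
\]
\[
E_7:\ 1,\tfrac32,\tfrac32,2,2,\tfrac52,3;\qquad E_8:\ 2,2,3,3,4,4,5,6.
\]

Suppose $J_C\neq0$. In types $F_4$ and $E_6$, the $i$th coordinate is bounded at both real places. It lies in $\mathfrak n^{-b_i}$, for an ideal $\mathfrak n$ of norm $\asymp R$ depending only on $f$. In types $E_7$ and $E_8$, it is integral and bounded at $v_1$, and it is $O(R^{b_i})$ at $v_0$ by Proposition \ref{realprop}(c). In all cases it takes $O(R^{b_i})$ values.

\begin{lemma}\label{regular}
The regular classes contribute $O(T^\epsilon R^{\langle\rho,\mu\rangle})$.
\end{lemma}

\begin{proof}
Fix one of the finitely many classes of Cartan subgroups $B\subset G$. On $B$ we have $|O_\gamma(k)|\asymp|\cF_b(\gamma)|$, in the notation of Section \ref{sec:real}. Cut $B$ into cubes of side $1/T$. On one cube the $i$th coordinate takes $O(1+R^{b_i}/T)=O(R^{b_i}/T)$ of its possible values. So a cube contains $O(T^{-\ell}R^{\langle\rho,\mu\rangle})$ contributing elements.

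Sobolev's inequality on the polyhedra where $\cF_b$ is smooth, together with Proposition \ref{realprop}(a), gives
\[
\sum_{\text{cubes}}\sup|\cF_b|\ll\sum_{\mathrm{ord}\,\partial\leqslant\ell}T^{\ell-\mathrm{ord}\,\partial}\|\partial\cF_b\|_1\ll T^{\ell+\epsilon}.
\]
Now apply Lemma \ref{oneclass}.
\end{proof}

Let $\cN_I$ be the number of contributing classes with centralizer conjugate to $I$. Put $z=\dim Z_I$. Let $n_z$ be the smallest $b_i$ plus the sum of the $z-1$ largest.

\begin{lemma}\label{singular}
For $z\geqslant1$ we have $\cN_I\ll R^{n_z}$. If $\bG$ has type $E_7$ and $I$ has type $E_6$, then $\cN_I\ll R^{1/2}$.
\end{lemma}

\begin{proof}
The classes lie on the image of $Z_I$, an irreducible variety of dimension $z$. One of the coordinates with $b_i$ minimal is the character of a representation with finite kernel, so it is not constant on $Z_I$. Fix its value. What remains is a variety of dimension at most $z-1$ and bounded degree. The number of its points in a product of finite sets is at most a constant times the product of the $z-1$ largest cardinalities.

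In the special case, $\gamma$ is conjugate to $(2\omega_7^\vee)(t)$, with $t$ determined up to inversion. So $t+t^{-1}$ lies in $\cO_F$ and determines the class. It is bounded at $v_1$, and it is $O(R^{1/2})$ at $v_0$ by Proposition \ref{realprop}(c).
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Lemmas \ref{oneclass} and \ref{regular} and Proposition \ref{realprop}(b) give
\begin{equation}\label{tracebound}
\sum_\psi h(\nu_\psi)\widehat f(\psi)\ll T^\epsilon\Big(f(1)T^{u+r}+R^{\langle\rho,\mu\rangle}+\sum_IT^{r+\min(u,|\Phi_I^+|)}\cN_I\Big),
\end{equation}
where $I$ runs over the classes of Levi subgroups with $1\leqslant z\leqslant\ell-1$. The data are as follows, listed for $z=1,2,\dots$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|l|l}
&\log R/\log T&\langle\rho,\mu\rangle&n_z&\max|\Phi_I^+|\\ \hline
F_4&32/17&8&1,4,6&9,4,1\\
E_6&46/21&11&1,4,6,8,10&20,12,6,3,1\\
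E_7&13/5&27/2&1,4,\frac{13}2,\frac{17}2,\frac{21}2,12&36,20,12,6,3,1\\
E_8&15/7&29&2,8,13,17,21,24,27&63,36,20,12,6,3,1
\end{array}
\]

In type $F_4$ the largest non-identity term in \eqref{tracebound} is $R^8=T^{16}/P$. In type $E_6$ it is $T^3R^{10}=T^{26}/P$. Summing over the functions $f$ that make up $\cA*\cA$ gives $O(PT^{u+r+\epsilon})$ in both cases.

In type $E_7$, a Levi subgroup with $z=1$ is either of type $E_6$ or has $|\Phi_I^+|\leqslant30$. The largest term is $T^{34}R^{1/2}$. In type $E_8$ it is $T^{58}R^2$. Dividing by \eqref{gain} gives $T^{34}R^{-7}=T^{79/5}$ and $T^{58}R^{-15}=T^{181/7}$. Since $181/7<26$, a dyadic summation completes the proof. \qed

\section{Bounds for real orbital integrals}\label{sec:real}

\subsection{Results of Harish-Chandra}

Let $B$ be a Cartan subgroup. Let $\cF_k$ be Harish-Chandra's invariant integral of $k$ on $B$, that is, the orbital integral multiplied by the Weyl denominator with its usual sign. We use the following facts \cite{HC1,HC2}.
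\begin{enumerate}
\item[(H1)] $\cF_k$ is smooth away from the walls defined by non-compact imaginary roots, and smooth up to each wall from either side. The jump of a derivative of order $n$ across a wall is a derivative of order $n$ of the invariant integral on an adjacent Cartan subgroup. The compact part of that subgroup has dimension one less.
\item[(H2)] The centre of the enveloping algebra acts on $\cF_k$ through the Harish-Chandra homomorphism.
\item[(H3)] For each derivative $\partial$, the seminorm $k\mapsto\sup|\partial\cF_k|$ is continuous on the Schwartz space.
\item[(H4)] Let $\gamma\in B$ have centralizer $I$, and let $B$ be fundamental in $I$. Then $|O_\gamma(k)|$ is a constant multiple of the absolute value at $\gamma$ of a derivative of $\cF_k$ of order $|\Phi_I^+|$.
\end{enumerate}
There are finitely many pairs $(B,I)$ up to conjugacy. Apply (H3) and (H4) to a smooth truncation of $\Xi$. Uniformly in semisimple $\gamma$, we get
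\begin{equation}\label{HCbound}
O_\gamma\big(\Xi\cdot\mathbf 1_{\{\mathrm{dist}(g,K)\leqslant s\}}\big)\ll(1+s)^A .
\end{equation}
This holds for complex groups as well.

\subsection{Spherical functions}

If $k$ is a spherical Schwartz function with Abel transform $b$, we write $\cF_b=\cF_k$. Put $\|b\|_{p,J}=\|(1+|x|)^Jb\|_{L^p(\ga)}$.

\begin{lemma}\label{band}
Let $G$ be the group of real points of any simply connected split semisimple group. Let $p\in\{1,\infty\}$, let $\partial$ have order $n$, and let $\epsilon>0$. There is $J$ such that
\[
\|\partial\cF_b\|_{L^p(B)}\ll T^{n+\epsilon}\|b\|_{p,J}
\]
whenever the Fourier transform of $b$ is supported in $|\nu|\leqslant T$.
\end{lemma}

\begin{proof}
We induct on the dimension of the compact part of $B$. When it is zero, $\cF_b$ is essentially $b$, and the claim is Bernstein's inequality.

In general, let $\ga_B\subset\ga$ be the split part of $\mathrm{Lie}\,B$, and let $G_1$ be the derived group of its centralizer. Then $B$ is the product of $\exp\ga_B$, a compact Cartan subgroup of $G_1$, and a finite subgroup of $K$ that commutes with $G_1$. By parabolic descent, $t\mapsto\cF_b(te^x)$ is a multiple of the invariant integral on $G_1$ attached to the slice $b(\cdot+x)$. Derivatives in $x$ cost a factor $T$, by Bernstein's inequality. Taking $L^p$ norms in $x$, we reduce to the case where $B$ is compact.

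In this case (H3), with the continuity of the inverse spherical transform on Schwartz spaces \cite{TV}, gives a crude bound
\begin{equation}\label{crude}
\|\partial\cF_b\|_\infty\ll T^A\|b\|_{p,J}.
\end{equation}
This handles bounded frequencies. Cut the remaining frequencies into $O(T^\epsilon)$ shells of radius $\tau$ and width $\tau^{1-\epsilon}$, using radial cutoffs $\xi_\tau$. Fix one shell. Let $b_j$ be obtained from $b$ by the Fourier multiplier $\xi_\tau(\nu)(1-|\nu|^2/\tau^2)^j$. Then
\[
\|b_j\|_{p,J}\ll\tau^{(\ell-j)\epsilon}\|b\|_{p,J}.
\]

Put $f_j=\partial\cF_{b_j}$, a periodic function on $\mathrm{Lie}\,B$. The Killing form is negative definite there. So (H2) gives
\[
(\tau^2-\nabla^2)f_j=\tau^2f_{j+1}
\]
away from the walls. As an identity of distributions, each wall adds a double layer with density the jump $[f_j]$, and a single layer with density the jump $[f_j']$ of the normal derivative.

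Convolve with the fundamental solution of $\tau^2-\nabla^2$. It is positive and has integral $\tau^{-2}$. Over a hyperplane at distance $s$ from the origin, its integral is $e^{-\tau s}/2\tau$, and the absolute value of its normal derivative has integral $e^{-\tau s}/2$. Therefore
\[
\|f_j\|_p\leqslant\|f_{j+1}\|_p+O\big(\tau^{-1/p}\|[f_j]\|_p+\tau^{-1-1/p}\|[f_j']\|_p\big),
\]
where the last two norms are taken on the walls.

By (H1) and induction, $\|[f_j]\|_p\ll\tau^{n+1/p+\epsilon}\|b_j\|_{p,J}$. For $p=1$ we have written a value on the wall as the integral of one more derivative, taken in the split direction of the adjacent Cartan subgroup. The same bound holds for $[f_j']$ with $n+1$ in place of $n$. Hence, for each fixed $j$,
\[
\|f_0\|_p\leqslant\|f_j\|_p+O(\tau^{n+(\ell+1)\epsilon}\|b\|_{p,J}).
\]
For large $j$ the first term is $O(\|b\|_{p,J})$, by \eqref{crude}. Sum over the shells.
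\end{proof}

\begin{prop}\label{realprop}
Let $k$ and $b$ be as in Section \ref{sec:test}, and let $\gamma\in G$ be semisimple with centralizer $I$.
\begin{enumerate}
\item[(a)] If $\partial$ has order $n$, then $\|\partial\cF_b\|_{L^1(B)}\ll T^{n+\epsilon}$.
\item[(b)] $O_\gamma(k)\ll T^{r+\min(u,|\Phi_I^+|)+\epsilon}$.
\item[(c)] $O_\gamma(k)=0$ unless the logarithm of the hyperbolic part of $\gamma$ is conjugate into the convex hull of the support of $b$.
\end{enumerate}
\end{prop}

\begin{proof}
Split $b$ into its frequencies below $T$ and dyadic ranges above $T$. By \eqref{bbounds} the norms of the latter pieces decay rapidly. Lemma \ref{band} then gives (a), and also $\|\partial\cF_b\|_\infty\ll T^{r+n+\epsilon}$. With (H4), this proves (b) with exponent $r+|\Phi_I^+|$.

Since $h\geqslant0$ on $i\ga$, we have $|k|\leqslant k(1)\Xi$. So \eqref{HCbound} proves (b) with exponent $r+u$.

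By descent, $\cF_b(te^x)=0$ unless $x$ lies in the projection of the support of $b$ to $\ga_B$. This projection is an average over a subgroup of $W$. With (H4), this gives (c).
\end{proof}

\section{The classical groups and $G_2$}\label{sec:theta}

\subsection{Type $A$}

Let $G=\SL_n(\R)$ with $n\geqslant3$. We must obtain the exponent $(n-2)/4$.

Let $\mathrm U$ be the unitary group of $\sum x_i\overline x_i$ on $F'^n$. It is $\GL_n(\R)$ at $v_0$ and compact at $v_1$. It embeds in $\Sp_{2n}$ over $F$, and $F^n$ and $\sqrt aF^n$ are complementary Lagrangians. The metaplectic cover splits over $\mathrm U(\A)$, compatibly with the rational points \cite{GR}.

Let $\Theta$ be the theta function attached to the following vector in the Schr\"odinger model on $\A^n$. Take the standard Gaussian at $v_0$, the positive Gaussian fixed by $\SU(n)$ at $v_1$, and the characteristic function of the integers at the finite places. The function $\Theta$ and its derivatives are square integrable. Let $t_T$ be the element of the Siegel Levi at $v_0$ that sends $\phi(x)$ to $T^{n/4}\phi(T^{1/2}x)$. Put $\varphi(g)=\Theta(gt_T)$ for $g\in\GL_n^+(\R)$.

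The function $\varphi$ is right invariant under $\SO(n)$. It is left invariant under a fixed torsion-free congruence subgroup $\Gamma$ of the special unitary group. All terms of the theta series are positive at $g=1$, so $\varphi(1)\geqslant T^{n/4}$.

At $v_0$ the two Lagrangians are graphs of definite forms $\R^n\to(\R^n)^*$, so their $\GL_n(\R)$-orbits are open. Lemma \ref{wave} applies. It shows that the derivatives of $\varphi$ of order $m$ have $L^2$ norm $O(T^m)$ on compact sets.

By Dirichlet's theorem, $F'/F$ has a unit of norm one and infinite order. A power of it multiplies $\varphi$ by a constant of absolute value one. So $\varphi=\sum_{j\in\mathbb Z}\varphi_j$, where the centre acts on $\varphi_j$ by $t^{is_j}$, and the $s_j$ form a fixed arithmetic progression. In the Weil representation, the centre of the enveloping algebra of $\mathfrak{gl}_n$ acts by polynomials in the Euler operator. Hence each $\varphi_j$ restricts to a Maass form on $\Gamma\backslash G/K$, with $\lambda\ll1+|j|$.

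We have $\sum\|\varphi_j\|_2^2\ll1$, and the terms with $|j|>T^{1+\epsilon}$ are negligible. By Cauchy--Schwarz, some non-zero $\varphi_j$ with $|j|\leqslant T^{1+\epsilon}$ has $|\varphi_j(1)|\gg T^{n/4-1/2-\epsilon}\|\varphi_j\|_2$. \qed

\subsection{Types $B$, $C$, $D$ and $G_2$}

In each case we choose a group $\bG$ acting on a quadratic space $(V,Q)$ that is positive definite at $v_1$.
\begin{itemize}
\item For $B_n$ and $D_n$, let $\bG=\SO(V)$. Here $Q$ is diagonal, with $n$ entries $1$, and with $n+1$ or $n$ entries $-a$.
\item For $G_2$, let $\bG$ be the automorphism group of the octonion algebra $(-1,-1,a)_F$. Let $V$ be its trace zero part, with the norm form.
\item For $C_n$, let $\mathbb D=(-1,a)_F$ and $V=\mathbb D^n$, with $Q=\sum\overline x_ix_i$. Let $\bG$ be the unitary group.
\end{itemize}
Let $\bG_1$ be trivial, except in type $C_n$, where it is $\SL_1(\mathbb D)$ acting on the right. Let $G$ and $G_1$ be the identity components of the real groups at $v_0$.

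The group $G$ is transitive on the quadric $\cX=\{x\in V_{v_0}:Q(x)=1\}$. Let $\|\cdot\|$ be the standard majorant of $Q$. Its stabilizer $K$ is transitive on the sphere $\cX_0\subset\cX$ where $\|x\|=1$. We have $\cX/G_1=G/H$. The table gives $H$ up to components, and the codimension $c$ of its symmetric space in $G/K$.
\[
\begin{array}{c|cccc}
&B_n&D_n&G_2&C_n\\ \hline
H&\SO(n-1,n+1)&\SO(n-1,n)&\SU(2,1)&\Sp_{2n-2}(\R)\times\SL_2(\R)\\
c&n+1&n&4&2n-2
\end{array}
\]

In each case the $H$-invariant polynomials on $\g/\mathfrak h$ are generated by the quadratic form. So the invariant differential operators on $G/H$ are polynomials in the Casimir operator of $G$. Also, the $G\times G_1$-invariant second order operators on $\cX$ that kill constants are spanned by the two Casimirs. Hence, as an operator on $V_{v_0}$, the Casimir of $\SO(V)$ is a non-zero multiple of that of $G$ plus a multiple of that of $G_1$.

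Fix a lattice in $V$ that represents $1$, and torsion-free congruence subgroups $\Gamma,\Gamma_1$ preserving it. Let $\psi$ be a non-constant Maass form on $Y=\Gamma\backslash G/K$. Let $\theta_\psi$ be the integral of $\psi\otimes1$ against the Siegel theta kernel of the lattice. This is a Hilbert modular form of fixed level and fixed, possibly half-integral, weight. It is holomorphic at $v_1$. At $v_0$ it is a Laplace eigenfunction, and its eigenvalue is a non-constant affine function of $\lambda_\psi^2$. It is cuspidal, because $V$ is anisotropic and $\int\psi=0$.

Let $x_j$ represent the orbits of $\Gamma\times\Gamma_1$ on the lattice points with $Q=1$. Let $H_j\subset G\times G_1$ be their stabilizers, and let $\Gamma_j=H_j\cap(\Gamma\times\Gamma_1)$. Define a bounded $K\times G_1$-invariant function on $\cX$ by
\[
\widetilde\psi=\sum_j\widetilde\psi_j,\qquad\widetilde\psi_j(g^{-1}x_j)=\int_{\Gamma_j\backslash H_j}\psi(hg)\,dh .
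\]
Its constant value $\cP\psi$ on $\cX_0$ is a period as in Lemma \ref{Kuz}, of codimension $c$. By unfolding, the first Fourier coefficient of $\theta_\psi$ is a non-zero elementary factor times
\[
\int_\cX\widetilde\psi(x)e^{-2\pi y\|x\|^2}dx .
\]
Suppose $\cP\psi\neq0$. Then $\theta_\psi\neq0$, since the Laplace transform is injective. Also $\nu_\psi$ is determined by $\lambda_\psi$, since $\widetilde\psi$ is a non-zero function on $G/H$. So we may choose the basis of Maass forms to contain at most one element with $\cP\psi\neq0$ for each Laplace eigenvalue.

The lifts of these elements with $0<\lambda_\psi\leqslant T$ are non-zero and orthogonal. We count them as in \cite{BM2}. Let $f_i$ be the normalized lifts, and let $y$ denote the height in a cusp, so that the measure is $dy/y^2$. The $f_i$ have frequency $O(T)$ at $v_0$ and $O(1)$ at $v_1$. Sobolev's inequality gives $\sum|f_i|^2\ll T^2\max(1,y)$. The horospherical tori have diameter $O(y^{-1/2})$, and $f_i$ has mean zero on them. By Poincar\'e's inequality, half the mass of each $f_i$ lies in a region $y\ll T^2$. Integrating over this region shows that there are $O(T^2\log T)$ lifts.

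Lemma \ref{Kuz} now gives $\psi$ with $\lambda_\psi\leqslant T$ and $|\cP\psi|^2\gg T^{c-2-\epsilon}$. In each case $(c-2)/2$ is the exponent of Theorem \ref{thm2}. \qed

\end{document}
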